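\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}
\title[A regularity criterion for the cutoff Boltzmann equation]{Distributional and classical solutions to the cutoff Boltzmann equation with large data: a scale invariant regularity criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q20, 35B44, 76P05}
\keywords{Boltzmann equation, hard spheres, soft potentials, conditional regularity, propagation of $L^p$ norms}

\begin{abstract}
We study the Boltzmann equation with angular cutoff in $\R^n$, $n\ge3$, for hard spheres, hard potentials and the full range of soft potentials. The data are bounded and rapidly decaying in velocity, and have arbitrary size. We prove that no singularity can form while the inverse mean free path remains bounded, up to a part that is small in the scale invariant space weak $L^n_x$. For hard spheres this is a condition on the mass density alone. In particular, in three dimensions a DiPerna--Lions solution whose density lies in $L^\infty_tL^q_x$ for some $q>3$ is unique and as smooth as its datum. Nothing is assumed on the local temperature or entropy, and vacuum is allowed. The proof rests on a new $L^p$ estimate for two consecutive collisions. The same estimate gives global hard sphere solutions for data that are small in a weighted $L^n_{x,v}$ space.
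\end{abstract}

\maketitle

\section{Introduction}

This work asks what must happen to a gas for a large solution of the Boltzmann equation to break down. We consider nonnegative solutions $f(t,x,v)$ of
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f,f)\ \ \mbox{in}\ \ (0,\infty)\times\R^{2n},\qquad f(0)=f_0,
\end{equation}
in dimension $n\ge3$. The collision operator is
\[
Q(f,g)=\int_{\R^n}\int_{S^{n-1}}\{f(v')g(v_*')-f(v)g(v_*)\}\,|u|^{-\lambda}\,b(\hat u\cdot\sigma)\,d\sigma\,dv_*,
\]
where $\hat u=u/|u|$ and
\[
u=v-v_*,\qquad v'=v-(u\cdot\sigma)\sigma,\qquad v_*'=v_*+(u\cdot\sigma)\sigma .
\]
Hard spheres correspond to $\lambda=-1$ with $b$ proportional to $|\hat u\cdot\sigma|$, and soft potentials to $\lambda>0$.

Global bounded solutions are known mostly in perturbative regimes. The iteration of Kaniel and Shinbrot \cite{KS} produces them near vacuum \cite{IS} and near local Maxwellians \cite{To}. Alonso and Gamba \cite{AG} treated both regimes for $0\le\lambda<n-1$ and integrable $b$, and showed that the solutions are classical and stable in $L^p$. See \cite{BGGL} for scattering and \cite{Ar,CDP,HJ} for data that are small in critical Lebesgue spaces.

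For large data one has the renormalized solutions of DiPerna and Lions \cite{DL}, whose regularity is open. According to the recent preprint \cite{OA}, they need not be unique for rough periodic data. Pointwise bounds for hard spheres in one space dimension are obtained in \cite{Zhu}. In three dimensions, singularities with unbounded density have been constructed from imploding Euler flows when $-2\le\lambda<-\sqrt3$, in \cite{BCG} for the Landau equation and in \cite{JSW} for the cutoff Boltzmann equation.

It is therefore natural to look for macroscopic conditions that exclude a singularity. Without cutoff, Imbert and Silvestre \cite{ImSi} proved smoothness when the mass, energy and entropy densities are bounded and the mass density is bounded below; see also \cite{FRW}. That theory uses the ellipticity of the collision operator, which is absent under the cutoff assumption. Conditional Maxwellian bounds with cutoff were studied in \cite{GPV}. Golding, Henderson and Silvestre \cite{GHS} recently gave criteria, with or without cutoff, in terms of the time integral of a weighted $L^\infty_{x,v}$ norm of $f$. They deduced that, for $\lambda>-\sqrt3$, a singularity cannot be a perturbation of the local Maxwellian of a known smooth isentropic implosion.

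We prove a criterion at the level of the scaling of the equation. For hard spheres it involves only the density $\rho=\int f\,dv$. There is a constant $\varepsilon_1>0$, depending only on the dimension, such that a solution with finite lifespan $T_*$ satisfies
\begin{equation}\label{HS}
\limsup_{t\uparrow T_*}\ \|(\rho(t)-N)_+\|_{L^{n,\infty}(\R^n)}\ge\varepsilon_1\qquad\mbox{for every }N .
\end{equation}
Thus the solution continues if $\rho$ stays bounded in $L^q$ for some $q>n$. The same holds if $\rho^n$ is uniformly integrable, or if $\rho\le N+c/|x-x_0(t)|$ with $c$ small. In particular the temperature cannot blow up unless the density does. Theorem \ref{main} gives the corresponding statement for every $-1\le\lambda<n$, with the density replaced by the inverse mean free path. Theorem \ref{weak} shows that a renormalized solution which satisfies the criterion is the bounded solution. These results play the role that the Prodi--Serrin conditions, and their weak $L^3$ endpoint \cite{Ko}, play for the Navier--Stokes equations. To our knowledge no such criterion was available for the cutoff equation. We stress that it is conditional: we do not decide whether a gas of hard spheres can blow up.

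The proof follows one particle through the gas. A single collision may increase a weighted $L^p$ norm by a fixed factor. We show that two consecutive collisions cannot do so, because the collision with the larger relative speed randomizes the flight between them, and a random flight seldom meets a dense region. Collisions of a fast particle with a slow one are frequent, but they decrease the weighted norm.

Several ingredients are classical. The representation of the gain term and its bound with large polynomial weights go back to Carleman \cite{Ca} and Arkeryd \cite{Ak}; see also \cite{GMM}. Lemma \ref{approx} is a version of the regularizing property of the gain term \cite{Li}. Iterating Duhamel's formula is the method of Vidav \cite{Vi} and Guo \cite{Gu}, and a pointwise bound for the gain term in the spirit of Lemma \ref{gain} is used in \cite{DHWY}. The summation in Lemma \ref{aver} is modeled on Keel and Tao \cite{KT}, and the weak--strong uniqueness argument is of the type introduced by Lions \cite{Li}. The new step is Lemma \ref{two}, where the background is the unknown solution itself and is controlled only in a critical norm.

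Section 2 constructs the maximal solution and propagates its regularity. Section 3 proves the $L^p$ estimate. Section 4 contains the criterion and its applications to renormalized solutions and to small data.

\subsection{Assumptions on the model}
We assume throughout that
\begin{itemize}
\item[\it(A.1)] $-1\le\lambda<n$;
\item[\it(A.2)] $b\ge0$ belongs to $L^s(S^{n-1})$ for some $s>1$, and $\int_{S^{n-1}}b(\hat u\cdot\sigma)\,d\sigma=1$.
\end{itemize}
Integrability of $b$ is enough everywhere except in Lemma \ref{gain}. We write
\[
Q(f,g)=Q_+(f,g)-f\,R(g),\qquad R(g)(v)=\int_{\R^n}g(v_*)|v-v_*|^{-\lambda}\,dv_* .
\]

\subsection{Notation and spaces}
Let $\T=\partial_t+v\cdot\nabla_x$ and $f^\#(t,x,v)=f(t,x+tv,v)$. Put $w_m(v)=\max\{1,|v|\}^m$, and let $X_m$ be the space with norm $\|g\|_m=\|w_mg\|_{L^\infty}$. We abbreviate $\|g\|_{m,T}=\sup_{t\le T}\|g(t)\|_m$. The weak Lebesgue quasinorm is
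\[
\|\Lambda\|_{L^{n,\infty}}=\sup_{\tau>0}\ \tau\,|\{|\Lambda|>\tau\}|^{1/n}.
\]
Conjugate exponents carry a prime. Fix $1<p_0<\infty$ with $\lambda p_0'<n$, and for a function of $v$ set $[h]=\|w_{n+1}h\|_{L^{p_0}(\R^n)}$. By H\"older's inequality,
\begin{equation}\label{Rbound}
R(|h|)\le Cw_1[h],\qquad [h]\le C\|h\|_{2n+2},
\end{equation}
and the factor $w_1$ may be omitted if $\lambda\ge0$. Constants may always depend on $n$, $\lambda$ and $b$.

\section{Local solutions for large data}

\noindent\textbf{Definition.} A datum $f_0\ge0$ is \emph{admissible} if it belongs to every $X_m$ and has finite mass $M=\iint f_0$ and finite energy $E=\iint|v|^2f_0$. A \emph{distributional solution} in $[0,T]$ is a function $f\ge0$ which belongs to $L^\infty(0,T;X_m)$ for every $m$ and satisfies $f^\#(t)=f_0+\int_0^tQ(f,f)^\#\,ds$ almost everywhere.

\medskip

We first rewrite the gain term. Its weak form is
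\begin{equation}\label{weakform}
\int Q_+(f,f)\varphi\,dv=\iiint f(v)f(v_*)\,\varphi(v')\,|u|^{-\lambda}b\,d\sigma\,dv_*\,dv .
\end{equation}
Both $v'$ and $v_*'$ have the form $\xi=v_*+(u\cdot\theta)\theta$ with $\theta\in S^{n-1}$ and $\ell:=\hat u\cdot\theta\ge0$. By rotational symmetry there is a function $\bar b\ge0$, supported in $[0,1]$ and with $\int\bar b(\hat u\cdot\theta)\,d\theta=2$, such that
\[
\int_{S^{n-1}}\{\varphi(v')+\varphi(v_*')\}\,b\,d\sigma=\int_{S^{n-1}}\varphi(v_*+(u\cdot\theta)\theta)\,\bar b(\hat u\cdot\theta)\,d\theta .
\]

We attach each outcome $\xi$ to one of its two parents $v,v_*$. Since $|\xi|^2\le|v|^2+|v_*|^2$, at most one parent has modulus $\le|\xi|/4$ when $|\xi|>1$. If $|\xi|>1$ and there is such a parent, we select the other one. In all remaining cases we select the parent closer to $\xi$. Let $\chi(v,v_*,\xi)$ be $1$ if $v$ is selected and $0$ otherwise.

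Insert $1=\chi(v,v_*,v')+\chi(v_*,v,v')$ in \eqref{weakform} and exchange $v$ and $v_*$ in the second term. Then change variables from $(u,\theta)$ to $y=\xi-v_*$ and $\omega=\hat u$, so that $du\,d\theta=\ell^{-n}dy\,d\omega$. We find $Q_+(f,f)=G(f,f)$, where
\[
G(g,h)(\xi)=\int_{\R^n}h(v_*)|y|^{-\lambda}\int_{S^{n-1}}\bar b(\ell)\,\ell^{\lambda-n}\,\chi(v,v_*,\xi)\,g(v)\,d\omega\,dv_* ,
\]
with $\ell=\hat y\cdot\omega$ and $v=v_*+|y|\omega/\ell$. By polarization, $Q_+(g,h)+Q_+(h,g)=G(g,h)+G(h,g)$.

For $m\ge2n+2$ define
\[
A\phi(y)=\int_{S^{n-1}}\bar b(\ell)\,\ell^{m+\lambda-n}\,\phi\Big(\frac{|y|\omega}{\ell}\Big)d\omega,\qquad
\mu_m=\int_{S^{n-1}}\bar b(\ell)\,\ell^{m+\lambda-n}\,d\omega ,
\]
and let $A_{v_*}\phi(\xi)=\big(A[\phi(v_*+\cdot)]\big)(\xi-v_*)$. By dominated convergence $\mu_m$ decreases to zero. We fix $m_0\ge3n+4$ with $\mu_{m_0}\le1/64$. Finally, let
\[
\mathcal F=\{(\xi,v_*):\ |\xi|\le1\ \mbox{ or }\ |\xi|<m|v_*|\}.
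\]
Outside $\mathcal F$ the partner $v_*$ is much slower than $\xi$. On $\mathcal F$ one has
\begin{equation}\label{onF}
|\xi-v_*|\le(m+1)\,w_1(v_*).
\end{equation}

\begin{Lemma}\label{carleman}
For $m\ge m_0$,
\begin{equation}\label{G1}
w_m(\xi)|G(g,h)(\xi)|\le\int_{\R^n}|h(v_*)|\,|\xi-v_*|^{-\lambda}\,(16+8^m\one_{\mathcal F})\,A_{v_*}(w_m|g|)(\xi)\,dv_* .
\end{equation}
In particular,
\begin{equation}\label{G2}
w_m|G(g,h)|\le\|g\|_m\Big(\tfrac14R(|h|)+C_m[h]\Big).
\end{equation}
\end{Lemma}
\begin{proof}
We estimate $w_m(\xi)/w_m(v)$ where $\chi=1$. Suppose first that $|\xi|>1$ and $|v_*|=a|\xi|$ with $a\le1/4$. Then
\[
|v|\ge|y|/\ell-|v_*|\ge(1-2a)|\xi|/\ell ,
\]
so the ratio is at most $(1-2a)^{-m}\ell^m$. This is at most $16\,\ell^m$ if $a\le1/m$. If $a>1/m$ it is at most $2^m\ell^m$, and $(\xi,v_*)\in\mathcal F$.

In the remaining cases $(\xi,v_*)\in\mathcal F$, and either $|\xi|\le1$ or $|v|>|\xi|/4$. Also $\ell\ge1/\sqrt2$, because $v$ is the closer parent. So the ratio is at most $4^m\le8^m\ell^m$. This proves \eqref{G1}.

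To get \eqref{G2}, use $A1=\mu_m\le1/64$. The integral over $\mathcal F$ is bounded by \eqref{Rbound} if $\lambda\ge0$, and by \eqref{onF} if $\lambda<0$.
\end{proof}

\begin{Theorem}\label{local}
Let $f_0$ be admissible. There are a maximal time $T_*\in(0,\infty]$ and a unique function $f$ that is a distributional solution in $[0,T]$ for all $T<T_*$. It conserves mass and energy, and it has the following properties.
\begin{itemize}
\item[\it(i)] If $T_*<\infty$, then $[f(t,x,\cdot)]$ is not essentially bounded on $(0,T_*)\times\R^n$.
\item[\it(ii)] If the derivatives of $f_0$ of order at most $k$ belong to every $X_m$, then so do those of $f(t)$, uniformly in $[0,T]$. For $k\ge1$ the solution is classical.
\item[\it(iii)] If $f_0\le Ce^{-\beta|v|^2}$ with $\beta>0$, then $f\le C_Te^{-\beta_T|v|^2}$ in $[0,T]$ for some $\beta_T>0$.
\end{itemize}
\end{Theorem}
\begin{proof}
If $\T g+\nu g=J$ with $\nu\ge0$, and $w_m|J|\le a\nu+c(t)$ in $[0,T]$ for a constant $a$, then integration along characteristics gives
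\begin{equation}\label{comp}
\|g\|_{m,T}\le\|g(0)\|_m+a+\int_0^Tc(t)\,dt .
\end{equation}
Moreover, for $f\ge0$ and $m\ge m_0$, estimate \eqref{G2} with the weights $m$ and $m+1$, together with \eqref{Rbound}, gives
\begin{equation}\label{lin}
w_m\big(|G(d,f)|+|G(g,d)|+|gR(d)|\big)\le\|d\|_m\Big(\tfrac14R(f)+C\|f\|_m+C\|g\|_{m+1}\Big).
\end{equation}

\emph{Existence and uniqueness.} Put $f^0=0$, and define $f^{k+1}\ge0$ by
\[
\T f^{k+1}+R(f^k)f^{k+1}=G(f^k,f^k),\qquad f^{k+1}(0)=f_0 .
\]
By \eqref{G2} and \eqref{comp},
\begin{equation}\label{iter}
\|f^{k+1}\|_{m,T}\le\|f_0\|_m+\big(\tfrac14+C_mT\|f^k\|_{m_0,T}\big)\|f^k\|_{m,T}.
\end{equation}
So the iterates are bounded in $X_{m_0+1}$ for a time that depends only on $\|f_0\|_{m_0+1}$. With $d^k=f^k-f^{k-1}$ we have
\[
\T d^{k+1}+R(f^k)d^{k+1}=G(d^k,f^k)+G(f^{k-1},d^k)-f^kR(d^k).
\]
By \eqref{lin} and \eqref{comp}, the sequence converges in $X_{m_0}$ for a short time.

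The same computation and Gronwall's lemma show that two nonnegative solutions bounded in $X_{m+1}$ satisfy
\begin{equation}\label{stab}
\|f-\tilde f\|_{m,T}\le C\|f(0)-\tilde f(0)\|_m ,
\end{equation}
with $C$ depending on $T$ and on these bounds. In particular the solution is unique. For any $m$, \eqref{iter} bounds the iterates in $X_m$ for a time that depends only on $m$ and $\|f_0\|_{m_0+1}$. Restarting, we see that $f$ remains in every $X_m$ as long as it remains in $X_{m_0+1}$.

By \eqref{weakform},
\[
\int(1+|v|^2)\big(Q_+(g,g)+gR(g)\big)\,dv\le C\|g\|_{m_0}\int g\,dv\qquad(g\ge0).
\]
Hence the iterates and their limit are bounded in $L^1$. Both collision terms are then integrable against $1+|v|^2$, and mass and energy are conserved.

\emph{Proof of (i).} If $[f]\le K$, then \eqref{G2} and \eqref{comp} give $\frac34\|f\|_{m,t}\le\|f_0\|_m+C_mK\int_0^t\|f\|_{m,s}\,ds$. So $\|f\|_{m_0+1}$ stays bounded up to $T_*$, and the solution continues.

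\emph{Proof of (ii).} The equation is invariant under $x\mapsto x+h$ and under $(x,v)\mapsto(x+th,v+h)$. Let $Z$ denote a generator of one of these translations $\tau$, and $D$ the corresponding difference quotient. The case $k=1$ follows from \eqref{stab} with $\tilde f=\tau f$.

Assume the statement for some $k\ge1$, and let $g=Z^\alpha f$ with $|\alpha|=k$. Then $\T g=Q(g,f)+Q(f,g)+J$, where $J$ is a symmetric sum of collision terms in derivatives of order less than $k$. Hence
\[
\T Dg+R(f)Dg=G(Dg,f)+G(f,Dg)-fR(Dg)+J',
\]
where $J'=Q(\tau g,Df)+Q(Df,\tau g)+DJ$ is bounded in every $X_m$ uniformly in $h$. By \eqref{lin} and \eqref{comp}, so is $Dg$. This gives the statement for $k+1$.

\emph{Proof of (iii).} Let $K\ge1$, $e(v)=\min\{|v|^2,K\}$ and $a(t)=a_0\exp(-t)$ with $a_0\le\beta/2$. Put $W=\exp(ae)$, $g=Wf$ and $m=m_0+2$. Then
\[
\T g+(R(f)+ae)g=WG(f,f).
\]
If $|\xi|^2\ge16K$, the selected parent has $|v|^2\ge K$, and so $WG(f,f)=G(g,f)$. If $|\xi|^2<16K$, we use $W(\xi)\le W(v)W(v_*)$ to get $WG(f,f)\le G(g,f)+G(g,g-f)$. Since $0\le g-f\le a|v|^2g$, in this region
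\[
w_mG(g,g-f)\le Ca(1+\sqrt e)\|g\|_m^2\le\tfrac14ae\|g\|_m+Ca\big(\|g\|_m^2+\|g\|_m^3\big).
\]
So $Y(t)=\|g\|_{m,t}$ satisfies $\frac34Y(t)\le C+C\int_0^t(Y+a_0Y^2+a_0Y^3)\,ds$, with $C$ independent of $K$ and $a_0$. For small $a_0$ this bounds $Y$ in $[0,T]$. Let $K\to\infty$.
\end{proof}

\section{Propagation of $L^p$ norms}

From now on $f$ is the solution of Theorem \ref{local}. The quantity $r^{-\lambda}\int_{|v-\xi|\le r}f\,dv$ measures the frequency of collisions at relative speed about $r$. Divided by $r$, it is an inverse mean free path.

\medskip

\noindent\textbf{Definition.} Let $0<\kappa\le1$, $N\ge0$ and $\varepsilon>0$. We say that $f$ satisfies $H(\kappa,N,\varepsilon)$ in a time interval $I$ if there is a function $\Lambda(t,x)\ge0$ such that, for a.e.\ $t\in I$,
\begin{equation}\label{H}
r^{-\lambda}\int_{|v-\xi|\le r}f(t,x,v)\,dv\le r\Lambda(t,x)+N\max\{r,r^\kappa\},\qquad \|\Lambda(t)\|_{L^{n,\infty}}\le\varepsilon .
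\end{equation}
The first inequality is required for a.e.\ $x$, all $\xi\in\R^n$ and all $r>0$.

\medskip

For hard spheres one may take $\Lambda=(\rho-N)_+$. For any $\lambda$, the condition holds in $[0,T]$, $T<T_*$, with $\Lambda=0$, $\kappa=\min\{1,n-\lambda\}$ and $N$ large.

In this section we fix $1<p<\infty$, $m\ge m_0$ and $\kappa$, and constants may depend on them.

\subsection{Two preliminary estimates}

\begin{Lemma}\label{approx}
The norm of $A$ on $L^p(|y|^{-\lambda}dy)$ is at most $\mu_m$. For every $\eta>0$ there are a positive linear operator $A'$ and a number $L\ge1$ such that $A-A'$ has norm at most $\eta$ on this space, and
\begin{equation}\label{Aprime}
|A'\phi(y)|\le L|y|^{-n}\int_{|y|/L\le|u|\le L|y|}|\phi(u)|\,du .
\end{equation}
\end{Lemma}
\begin{proof}
The substitution $\phi(e^\tau\theta)=e^{-\tau(n-\lambda)/p}F(\tau,\theta)$ is an isometry onto $L^p(\R\times S^{n-1})$. It turns $A$ into
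\[
A_kF(\tau,\theta)=\int_{S^{n-1}}k(\ell)F(\tau-\log\ell,\omega)\,d\omega,\qquad \ell=\theta\cdot\omega,
\]
where $k(\ell)=\bar b(\ell)\,\ell^{m+\lambda-n+(n-\lambda)/p}$. An operator of this form has norm at most $\int k\,d\omega$ on every Lebesgue space, and $\int k\,d\omega\le\mu_m$. At the cost of an error $\eta/2$ we may thus assume that $k$ is bounded and vanishes near $\ell=0$.

Let $A'$ be $A_k$ followed by the average in $\tau$ over an interval of half length $h$. Its kernel is bounded and vanishes for large $|\tau-\tau'|$, which gives \eqref{Aprime}.

Let $Y_d$ be a spherical harmonic of degree $d$. By the Funk--Hecke formula, $A_k$ multiplies $e^{i\zeta\tau}Y_d$ by
\[
c(\zeta,d)=\int_{S^{n-1}}k(\ell)\,\ell^{-i\zeta}\,\Pi_d(\ell)\,d\omega ,
\]
where $\Pi_d$ is the Gegenbauer polynomial with $\Pi_d(1)=1$. We have $|\Pi_d|\le1$ and, since $n\ge3$, $\Pi_d(\ell)\to0$ for $|\ell|<1$. So $c\to0$ as $d\to\infty$, uniformly in $\zeta$. For fixed $d$, $c\to0$ as $|\zeta|\to\infty$ by the Riemann--Lebesgue lemma. Therefore the multiplier $\big(1-\frac{\sin h\zeta}{h\zeta}\big)c(\zeta,d)$ of $A_k-A'$ tends to zero uniformly as $h\to0$. Thus $A_k-A'\to0$ in norm on $L^2$, and on $L^p$ by interpolation.
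\end{proof}

We write $z=(t,x)$. Given a velocity $\zeta$, we put $z_s=(t-s,x-s\zeta)$. All cubes have sides parallel to the axes.

\begin{Lemma}\label{aver}
Let $1<q<\infty$ and $0<l\le\infty$. Let $V\ge0$ on $\R^{1+n}$ satisfy
\[
|\{x\in\Omega:V(t,x)>\tau\}|\le(\varepsilon/\tau)^n
\]
for a.e.\ $t$, all $\tau>0$ and all cubes $\Omega$ of side at most $l$. If $K\subset\R^n$ is a cube of side $r$ and $\Phi,\Psi\ge0$ are functions of $z$, then
\[
\int_{\R^{1+n}}\int_K\int_0^{l/r}(V^{1/q'}\Phi)(z_s)\,(V^{1/q}\Psi)(z)\,r\,ds\,d\zeta\,dz\le C_q\,\varepsilon\,|K|\,\|\Phi\|_{L^q}\|\Psi\|_{L^{q'}} .
\]
\end{Lemma}
\begin{proof}
Let $E_i=\{2^i\varepsilon<V\le2^{i+1}\varepsilon\}$ for $i\in\mathbb Z$. Fix $s\le l/r$. As $\zeta$ ranges over $K$, the points $x\pm s\zeta$ fill cubes of side $rs$. So the proportion of $\zeta\in K$ with $z_{\pm s}\in E_i$ is at most $\min\{1,(2^irs)^{-n}\}$.

Apply H\"older's inequality in $(z,\zeta)$ on the set where $z_s\in E_i$ and $z\in E_j$, and then integrate in $s$. This set contributes at most
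\[
2\varepsilon|K|\,c_{i-j}\,\|\Phi\one_{E_i}\|_{L^q}\|\Psi\one_{E_j}\|_{L^{q'}},\qquad
c_{i-j}=\int_0^\infty g(2^i\tau)^{1/q'}g(2^j\tau)^{1/q}\,\frac{d\tau}{\tau},
\]
where $g(\tau)=\min\{\tau,\tau^{1-n}\}$. Since $g$ decays like a power at both ends, $\sum_ic_i<\infty$. The sets $E_i$ are disjoint, so the inequalities of Young and H\"older for sequences finish the proof.
\end{proof}

\subsection{Two consecutive collisions}
Let $I=[t_0,t_1]\subset[0,T_*)$ and $\nu=R(f)$. Denote by $L^q_\nu$ the Lebesgue space on $I\times\R^{2n}$ with weight $\nu$. If $\T U+\nu U=\nu\phi$, then Young's inequality gives $\T|U|^p+\nu|U|^p\le\nu|\phi|^p$. Hence
\begin{equation}\label{energy}
\max\Big\{\sup_{t\in I}\|U(t)\|_{L^p},\ \|U\|_{L^p_\nu}\Big\}\le\|U(t_0)\|_{L^p}+\|\phi\|_{L^p_\nu}.
\end{equation}
The solution with $U(t_0)=0$ is
\[
S\phi(z,\zeta)=\int_0^{t-t_0}\mathcal E\,(\nu\phi)(z_s,\zeta)\,ds,\qquad \mathcal E=\exp\Big(-\int_0^s\nu(z_\tau,\zeta)\,d\tau\Big),
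\]
and $S$ has norm at most one on $L^p_\nu$.

Define positive operators $P_0$ and $P_1$ by
\begin{align*}
\nu P_0\phi(z,\xi)&=\int f(z,v)|\xi-v|^{-\lambda}A_v\phi(z,\xi)\,dv,\\
\nu P_1\phi(z,\xi)&=\int f(z,v)|\xi-v|^{-\lambda}\one_{\mathcal F}(\xi,v)A_v\phi(z,\xi)\,dv ,
\end{align*}
with value zero where $\nu=0$. Jensen's inequality gives
\[
\nu|P_i\phi|^p\le\int f(z,v)|\xi-v|^{-\lambda}|A_v\phi|^p\,dv .
\]
Integrating in $\xi$ and using Lemma \ref{approx}, we see that $P_i$ has norm at most $\mu_m\le1/64$ on $L^p_\nu$. In view of \eqref{G1}, the dangerous term is $8^mP_1$. The next lemma shows that it is harmless after a previous collision.

\begin{Lemma}\label{two}
For every $\eta\in(0,1)$ there is $\varepsilon>0$, independent of $f$ and $N$, with the following property. For every $N\ge0$ there is $\delta>0$, depending also on $M$ and $E$, such that
\[
\|P_1SP_0\|_{L^p_\nu\to L^p_\nu}\le\eta
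\]
whenever $|I|\le\delta$ and $f$ satisfies $H(\kappa,N,\varepsilon)$ in $I$. If $N=0$ one may take $\delta=\infty$.
\end{Lemma}
\begin{proof}
\emph{Step 1: reduction to four bilinear forms.} Apply Lemma \ref{approx} with $\eta/4$, and define $P_i'$ with $A'$ in place of $A$. By Jensen's inequality as above, $\|P_i-P_i'\|\le\eta/4$. So it suffices to prove $\|P_1'SP_0'\|\le\eta/2$. Below, $C$ may depend on $L$, but not on $f$, $N$, $\varepsilon$ or $\delta$.

Let $\phi,\psi\ge0$. Put $L'=(m+1)L$ and
\[
\langle\phi\rangle(z,v,r)=r^{-n}\int_{r/L\le|\xi-v|\le Lr}\phi(z,\xi)\,d\xi .
\]
For $j,k\in\mathbb Z$ define
\begin{align*}
\Phi_j(z,\zeta)&=\int_{2^j\le|\zeta-v|<2^{j+1}}f(z,v)|\zeta-v|^{-\lambda}\langle\phi\rangle(z,v,|\zeta-v|)\,dv,\\
\Psi_k(z,\zeta)&=\int_{\substack{2^k\le|\zeta-v|<2^{k+1}\\ |\zeta-v|\le L'w_1(v)}}f(z,v)|\zeta-v|^{-\lambda}\langle\psi\rangle(z,v,|\zeta-v|)\,dv .
\end{align*}
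By \eqref{Aprime}, \eqref{onF} and Fubini's theorem, $\int\nu\psi\,P_1'SP_0'\phi\le C\mathcal I$, where
\[
\mathcal I=\sum_{j,k}\int_{I\times\R^n}\int_{\R^n}\int_0^{t-t_0}\mathcal E\,\Phi_j(z_s,\zeta)\,\Psi_k(z,\zeta)\,ds\,d\zeta\,dz .
\]
Here $\zeta$ is the velocity during a flight of duration $s$. The collisions at its two ends have relative speeds about $2^j$ and $2^k$.

Let $l_0=\varepsilon/N\in(0,\infty]$ and $\bar r=2^{\max\{j,k\}}$. Call the flight \emph{short} if $s\max\{\bar r,\bar r^\kappa\}\le l_0$, and \emph{long} otherwise. For an integer $D\ge1$ to be chosen, we split $\mathcal I$ into
\[
\begin{array}{ll}
\mathcal I_1:\ \mbox{short flights with } j\ge k,\qquad&\mathcal I_2:\ \mbox{short flights with } j<k,\\[2pt]
\mathcal I_3:\ \mbox{long flights with } k\le j+D,\qquad&\mathcal I_4:\ \mbox{long flights with } k>j+D .
\end{array}
\]
We say that a form has norm at most $c$ at the exponent $q$ if it is bounded by $c\|\phi\|_{L^q_\nu}\|\psi\|_{L^{q'}_\nu}$. We have
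\[
\sum_j\Phi_j\le C\nu\|\phi\|_{L^\infty_\nu},\qquad \sum_j\int\Phi_j\,d\zeta\le C\int\nu\phi\,d\xi,
\]
and the same holds for $\Psi_k$ and $\psi$. Also $\int\nu\mathcal E\,ds\le1$ along a characteristic, whichever end of the flight is kept fixed. Hence each $\mathcal I_i$ has norm at most $C$ at the exponents $1$ and $\infty$.

We shall show that each $\mathcal I_i$ has norm at most $C\varepsilon$ at one suitable exponent. By the Riesz--Thorin theorem, $\mathcal I$ then has norm at most $C\varepsilon^\vartheta$ at the exponent $p$, for some $\vartheta=\vartheta(p,n,\kappa)>0$. Taking $\varepsilon$ small proves the lemma.

\emph{Step 2: velocity cubes.} Let $K$ be a dyadic cube of side $r=2^j$, and $K^*$ its $2r$-neighborhood. Set
\[
\mathcal A_K\phi(z)=r^{-\lambda-n}\int_{K^*}f(z,v)\int_{r/L\le|\xi-v|\le2Lr}\phi(z,\xi)\,d\xi\,dv
\]
and $a_j(z)=r\Lambda(z)+N\max\{r,r^\kappa\}$. For $\zeta\in K$ we have $\Phi_j\le C\mathcal A_K\phi$ and $\Psi_j\le C\mathcal A_K\psi$. By \eqref{H} and H\"older's inequality,
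\begin{equation}\label{cube1}
\mathcal A_K\phi\le Ca_j^{1/q'}(\mathcal A_K\phi^q)^{1/q}\qquad(1<q<\infty).
\end{equation}
A given pair $(v,\xi)$ contributes to $\mathcal A_K$ for at most $C$ dyadic cubes, counting all sizes. Therefore
\begin{equation}\label{cube2}
\sum_K|K|\int\mathcal A_K\phi\,dz\le C\|\phi\|_{L^1_\nu}.
\end{equation}
Functions of $z$ are extended by zero outside $I\times\R^n$.

\emph{Step 3: short flights.} Fix $1<q<1+\kappa/n$. In $\mathcal I_1$ write $k=j-d$ with $d\ge0$, and let $\zeta\in K$, a dyadic cube of side $r=2^j$. Define $\Phi_K$ and $\Psi_{K,d}$ by
\[
\Phi_K^q=\mathcal A_K\phi^q,\qquad |K|\,\Psi_{K,d}^{q'}=\sum_{K'}|K'|\,\mathcal A_{K'}\psi^{q'},
\]
where $K'$ runs over the dyadic subcubes of $K$ of side $2^k$. Each of them satisfies $\mathcal A_{K'}\psi^{q'}\le2^{nd}\Psi_{K,d}^{q'}$, and $a_k\le2^{-\kappa d}a_j$. So \eqref{cube1} gives, for $\zeta\in K$,
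\[
\Phi_j\le Ca_j^{1/q'}\Phi_K,\qquad \Psi_k\le C\,2^{d(n/q'-\kappa/q)}\,a_j^{1/q}\,\Psi_{K,d}.
\]

Now $a_j=rV$, where $V=\Lambda+N_r$ and $N_r=N\max\{1,r^{\kappa-1}\}$. The flight is short exactly when $rs\le l:=\varepsilon/N_r$. The function $V$ satisfies the hypothesis of Lemma \ref{aver} with $2\varepsilon$ in place of $\varepsilon$. Indeed, for $\tau\ge2N_r$ this follows from \eqref{H}, and for $\tau<2N_r$ from $l^n\le(2\varepsilon/\tau)^n$. Using $\mathcal E\le1$, we obtain
\[
\mathcal I_1\le C\varepsilon\sum_{d\ge0}2^{d(n/q'-\kappa/q)}\sum_K|K|\,\|\Phi_K\|_{L^q}\|\Psi_{K,d}\|_{L^{q'}} .
\]
By H\"older's inequality and \eqref{cube2}, the sum over $K$ is at most $C\|\phi\|_{L^q_\nu}\|\psi\|_{L^{q'}_\nu}$. The sum over $d$ converges by the choice of $q$. Thus $\mathcal I_1$ has norm at most $C\varepsilon$ at the exponent $q$.

Exchanging the roles of $\phi$ and $\psi$, the same argument shows that $\mathcal I_2$ has norm at most $C\varepsilon$ at the exponent $q'$. If $N=0$ there are no long flights, and the proof is complete.

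\emph{Step 4: long flights.} Let $N>0$ and $\delta\le l_0$. A long flight then has $\bar r>1$ and $s>l_0/\bar r$. By \eqref{H}, the mean of $\Lambda(t,\cdot)$ over a cube of side $l$ is at most $C\varepsilon/l$. Moreover,
\begin{equation}\label{low}
\sum_{2^j\le J}a_j\le CJ(\Lambda+N)\qquad(J\ge1).
\end{equation}

Consider $\mathcal I_4$ with $\phi\le1$, and let $K$ have side $r=2^k$. We use \eqref{low} for $2^j\le1$, and $|\zeta-v|^{-\lambda}\le|\zeta-v|$ for $2^j>1$. This gives
\[
\sum_{j<k-D}\Phi_j\le C(\Lambda+N)+C2^{-D}r\rho .
\]
As $\zeta$ ranges over $K$, the point $x-s\zeta$ fills a cube of side $rs>l_0$. By conservation of mass,
\begin{align*}
\int_{l_0/r}^{\delta}\frac1{|K|}\int_K\sum_{j<k-D}\Phi_j(z_s,\zeta)\,d\zeta\,ds
&\le C\delta N+C2^{-D}M\int_{l_0/r}^\infty\frac{r\,ds}{(rs)^n}\\
&\le C\big(\delta N+2^{-D}Ml_0^{1-n}\big).
\end{align*}
Since $\Psi_k\le C\mathcal A_K\psi$ on $K$, estimate \eqref{cube2} shows that the norm of $\mathcal I_4$ at the exponent $\infty$ obeys the same bound.

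Consider $\mathcal I_3$ with $\psi\le1$, and let $K$ have side $r=2^j$. Now $\bar r\le2^Dr$, so that $rs>2^{-D}l_0$. Let $J>L'$. If $2^k>J$, the velocities in the integral defining $\Psi_k$ satisfy $|v|\ge J/L'$. Hence
\[
\sum_{k\le j+D}\Psi_k\le CJ(\Lambda+N)+C2^Dr\int_{|v|\ge J/L'}f\,dv .
\]
The last integral has norm at most $CEJ^{-2}$ in $L^1_x$. Take $z_s$ as the variable of integration, and average over the forward flights with $\zeta\in K$ as before. We find that the norm of $\mathcal I_3$ at the exponent $1$ is at most
\[
C\big(\delta J2^DN+2^{nD}EJ^{-2}l_0^{1-n}\big).
\]
Choose first $D$ large, then $J$ large, and finally $\delta$ small. Both norms are then at most $\varepsilon$.
\end{proof}

\begin{Theorem}\label{Lp}
Let $1<p<\infty$, $m\ge m_0$ and $0<\kappa\le1$. There are $\varepsilon>0$ and $C$, depending only on these numbers and on the kernel, with the following property. If $f$ satisfies $H(\kappa,N,\varepsilon)$ in $I=[t_0,t_1]\subset[0,T_*)$ and $|I|\le\delta$, then
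\[
\sup_{t\in I}\|w_mf(t)\|_{L^p(\R^{2n})}\le C\|w_mf(t_0)\|_{L^p(\R^{2n})}.
\]
Here $\delta>0$ depends also on $N$, $M$ and $E$, and $\delta=\infty$ if $N=0$.
\end{Theorem}
\begin{proof}
Let $h=w_mf$ and $H_0=\|h(t_0)\|_{L^p}$, and write $\|\cdot\|$ for the norm of $L^p_\nu$. Both $H_0$ and $\|h\|$ are finite, because $f$ has finite mass and is bounded in every $X_m$ on $I$. By \eqref{G1}, $\T h+\nu h=\nu\phi$ with
\[
0\le\phi\le16P_0h+8^mP_1h\le C_1P_0h,\qquad C_1=16+8^m .
\]
So $h=h^0+S\phi$, where $\|h^0\|\le H_0$ by \eqref{energy}. Apply Lemma \ref{two} with $\eta=(4\cdot8^mC_1)^{-1}$. Since all the operators are positive,
\[
\|P_1h\|\le\|P_1h^0\|+C_1\|P_1SP_0h\|\le H_0+C_1\eta\|h\| .
\]
Therefore $\|\phi\|\le\frac14\|h\|+8^m\|P_1h\|\le\frac12\|h\|+8^mH_0$. Together with $\|h\|\le H_0+\|\phi\|$, this gives $\|\phi\|\le CH_0$. We conclude by \eqref{energy}.
\end{proof}

\section{The regularity criterion}

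It remains to pass from $L^p$ bounds to the quantity in Theorem \ref{local}(i).

\begin{Lemma}\label{gain}
If $p<\infty$ is large enough and $m\ge3n+4$, then every function $g(v)\ge0$ satisfies
\[
w_{2n+2}\,Q_+(g,g)\le C\|w_mg\|_{L^p(\R^n)}^2 .
\]
\end{Lemma}
\begin{proof}
Let $h=w_mg$ and $c=\hat u\cdot\sigma$. Both $|v|$ and $|u|$ are at most $2\max\{|v'|,|v_*'|\}$, so
\[
w_{2n+2}(v)Q_+(g,g)(v)\le C\iint\frac{|u|^{-\lambda}b(c)}{w_{n+2}(u)}\,h(v')h(v_*')\,d\sigma\,du .
\]
We have $|v'-v|=|c||u|$ and $|v_*'-v|=\sqrt{1-c^2}\,|u|$. Polar coordinates and rotational invariance give
\[
\iint|c|^nh(v')^p\,d\sigma\,du=\iint(1-c^2)^{n/2}h(v_*')^p\,d\sigma\,du=|S^{n-1}|\,\|h\|_{L^p}^p .
\]
By H\"older's inequality, it suffices that
\[
|u|^{-\lambda}\,w_{n+2}(u)^{-1}\,b(c)\,\big(|c|\sqrt{1-c^2}\big)^{-n/p}
\]
belong to $L^{p/(p-2)}(d\sigma\,du)$. By (A.1) and (A.2), this holds for large $p$.
\end{proof}

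\begin{Theorem}\label{main}
Assume (A.1)--(A.2), and let $0<\kappa\le1$. There is $\varepsilon_0>0$, depending only on $n$, $\lambda$, $b$ and $\kappa$, with the following property. Let $f_0$ be admissible and let $T\le T_*$ be finite. If $f$ satisfies $H(\kappa,N,\varepsilon_0)$ in $(t_0,T)$ for some $N\ge0$ and some $t_0<T$, then $T<T_*$. In particular, the conclusions (ii) and (iii) of Theorem \ref{local} hold up to and beyond the time $T$.
\end{Theorem}
\begin{proof}
Fix $p>\max\{2n,2p_0\}$ as in Lemma \ref{gain}, and let $m=m_0$. Let $\varepsilon_0$ be the constant of Theorem \ref{Lp}. Increasing $t_0$, we may assume that $T-t_0\le\delta$. Then
\[
\mathcal N(t,x)=\|w_mf(t,x,\cdot)\|_{L^p(\R^n)}
\]
is bounded in $L^p_x$, uniformly for $t<T$. Drop the loss term in the equation and use Lemma \ref{gain} to get
\[
w_{2n+2}(v)f(t,x,v)\le\|f_0\|_{2n+2}+C\int_0^t\mathcal N(s,x-(t-s)v)^2\,ds .
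\]
Divide by $w_{n+1}$ and take the $L^{p_0}$ norm in $v$. The function $1/w_{n+1}$ belongs to every $L^q$ with $q\ge1$, and $p/2\ge p_0$. So H\"older's inequality and the substitution $y=x-(t-s)v$ give
\[
[f(t,x,\cdot)]\le C\|f_0\|_{2n+2}+C\int_0^t(t-s)^{-2n/p}\,\|\mathcal N(s)\|_{L^p}^2\,ds .
\]
Since $p>2n$, the right side is bounded for $t<T$. Theorem \ref{local}(i) shows that $T\ne T_*$.
\end{proof}

To state the criterion in Lebesgue norms, put $\rho_p(t,x)=\|f(t,x,\cdot)\|_{L^p(\R^n)}$, so that $\rho_1=\rho$.

\begin{Corollary}\label{cor}
Suppose that $T_*<\infty$.
\begin{itemize}
\item[\it(i)] Let $-1\le\lambda\le n-1$ and $p=n/(n-1-\lambda)\in[1,\infty]$. There is $\varepsilon_1>0$, depending only on the kernel and the dimension, such that
\[
\limsup_{t\uparrow T_*}\|(\rho_p(t)-N)_+\|_{L^{n,\infty}}\ge\varepsilon_1\qquad\mbox{for every }N .
\]
For hard spheres $p=1$, and this is \eqref{HS}.
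\item[\it(ii)] Let $-1\le\lambda<n$, $1\le p\le\infty$ and $n<q<\infty$ satisfy $\frac nq<n-\lambda-\frac np\le1$. Then $\limsup_{t\uparrow T_*}\|\rho_p(t)\|_{L^q}=\infty$. In particular, for $-1\le\lambda<0$ the density is unbounded in $L^q$ for every $q>n/|\lambda|$.
\end{itemize}
\end{Corollary}
\begin{proof}
Let $\mu=n-\lambda-n/p$. By H\"older's inequality, the left side of the first inequality in \eqref{H} is at most $c_0r^\mu\rho_p$, with $c_0=c_0(n,p)$.

In case (i) we have $\mu=1$. Apply Theorem \ref{main} with $\kappa=1$, $\Lambda=c_0(\rho_p-N)_+$ and $c_0N$ in place of $N$.

In case (ii) let $\vartheta=n/q$ and $\kappa=(\mu-\vartheta)/(1-\vartheta)\in(0,1]$. Young's inequality gives
\[
c_0r^\mu\rho_p\le r\Lambda+Nr^\kappa,\qquad \Lambda=N^{1-q/n}(c_0\rho_p)^{q/n}.
\]
If $\rho_p$ were bounded in $L^q$ near $T_*$, then $\Lambda$ would be uniformly small in $L^n$ for large $N$. This contradicts Theorem \ref{main}.
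\end{proof}

\noindent\textbf{Remark:} Equation \eqref{BE} is invariant under the two scalings
\[
f\mapsto a\,f(at,ax,v),\qquad f\mapsto a^{n-1-\lambda}f(t/a,x,av).
\]
Both preserve the norm of $\rho_p$ in $L^\infty_tL^{n,\infty}_x$ for the exponent $p$ in (i). We do not know whether a large bound on $\rho_p$ in $L^\infty_tL^n_x$ is enough, as it is for the Navier--Stokes equations \cite{ESS}.

\medskip

\noindent\textbf{Remark:} The density profiles of the isentropic implosions used in \cite{BCG,JSW} behave like $|x|^{-a}$ with $a<6-3\sqrt3<1$. By \eqref{HS}, a finite mass solution for three dimensional hard spheres cannot blow up with $\rho\le C(1+|x|^{-a})$ for any $a<1$. This holds whatever its temperature is and however far it is from a local Maxwellian. Note also that a Gaussian bound as in Theorem \ref{local}(iii) is the hypothesis on the solution in the long time derivation of the Boltzmann equation in \cite{DHM}. For data with Gaussian tails, such a bound now follows from a bound on the density.

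\subsection{Regularity and uniqueness of renormalized solutions}
Call $F\ge0$ a \emph{mild solution with nonincreasing energy} in $[0,T]$ if the following two conditions hold. For a.e.\ $(x,v)$, the functions $Q_+(F,F)^\#$ and $(FR(F))^\#$ are integrable in time and $F^\#(t)=f_0+\int_0^tQ(F,F)^\#\,ds$. For a.e.\ $t$, one has $\iint(1+|v|^2)F(t)\le M+E$. The solutions constructed in \cite{DL} have these properties.

\begin{Theorem}\label{weak}
Let $f_0$ be admissible, and let $F$ be a mild solution with nonincreasing energy in $[0,T]$. If $F$ satisfies $H(\kappa,N,\varepsilon_0)$ in $(0,T)$ for some $\kappa$ and $N$, then $T<T_*$ and $F=f$. Moreover, it is the only such solution with datum $f_0$, whether or not the condition $H$ is imposed. For hard spheres the hypothesis holds if $\int F\,dv\in L^\infty(0,T;L^q(\R^n))$ for some $q>n$.
\end{Theorem}
\begin{proof}
We first show, without using the condition $H$, that $F=f$ in $[0,T']$ for every $T'<\min\{T,T_*\}$. Let $g=(f-F)_+$, $\tilde g=(F-f)_+$ and $\varphi=1+|v|^2$. Since $F\ge f-g\ge0$, along almost every characteristic
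\[
\T g\le Q_+(g,f)+Q_+(f,g)-gR(f)+fR(\tilde g).
\]
Each term on the right is integrable against $\varphi$, because $g\le f$ and $\tilde g\le F$. Using $\varphi(v')+\varphi(v_*')=\varphi(v)+\varphi(v_*)$ and \eqref{Rbound}, we obtain
\[
\iint\varphi g(t)\le\int_0^t\iint(g+\tilde g)\,R(\varphi f)\,dv\,dx\,ds\le C\int_0^t\iint\varphi\,(g+\tilde g)\,dv\,dx\,ds .
\]
The solution $f$ conserves mass and energy, so $\iint\varphi\tilde g\le\iint\varphi g$. Gronwall's lemma gives $g=\tilde g=0$.

If $T_*\le T$, then $f=F$ satisfies $H(\kappa,N,\varepsilon_0)$ in $(0,T_*)$, which contradicts Theorem \ref{main}. So $T<T_*$, and the first part of the proof gives uniqueness. The last assertion follows by taking $\Lambda=(\int F\,dv-N)_+$ with $N$ large.
\end{proof}

\subsection{Global solutions for small data in $L^n$}
When $N=0$, Theorem \ref{Lp} holds on arbitrarily long intervals, and the criterion can be recovered from its own conclusion. This replaces the pointwise smallness in \cite{IS,AG} by smallness in a norm that is critical for the spatial scaling. Results of this kind for certain soft potentials and Maxwell molecules are in \cite{HJ,CDP}. The following one includes hard spheres.

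\begin{Theorem}\label{small}
Let $-1\le\lambda\le n-2$. There are $\varepsilon_2>0$ and $C$ such that every admissible datum with $\|w_{m_0}f_0\|_{L^n(\R^{2n})}\le\varepsilon_2$ has $T_*=\infty$, and
\[
\sup_{t\ge0}\|w_{m_0}f(t)\|_{L^n(\R^{2n})}\le C\|w_{m_0}f_0\|_{L^n(\R^{2n})}.
\]
The mass, the energy and the $L^\infty$ norm of $f_0$ may be arbitrarily large.
\end{Theorem}
\begin{proof}
By H\"older's inequality,
\[
\int_{|v-\xi|\le r}f\,dv\le C\min\{1,r^{n-1}\}\,\|w_{m_0}f\|_{L^n_v},
\]
and $\min\{1,r^{n-1}\}\le r^{\lambda+1}$. So the first inequality in \eqref{H} holds with $N=0$ and $\Lambda=C\|w_{m_0}f\|_{L^n_v}$.

The function $Y(t)=\|w_{m_0}f(t)\|_{L^n(\R^{2n})}$ is continuous on $[0,T_*)$. By Theorem \ref{Lp} with $p=n$ and $\kappa=1$, we have $Y(t)\le CY(0)$ as long as $Y$ stays below a fixed threshold. If $\varepsilon_2$ is small, continuity shows that this bound holds on all of $[0,T_*)$. Decreasing $\varepsilon_2$ if necessary, $f$ satisfies $H(1,0,\varepsilon_0)$ there, and Theorem \ref{main} gives $T_*=\infty$.
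\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} \textsc{Alonso, R. J. and Gamba, I. M.}: Distributional and classical solutions to the Cauchy Boltzmann problem for soft potentials with integrable angular cross section. \textit{J. Stat. Phys.} \textbf{137}, 1147--1165 (2009).

\bibitem{Ak} \textsc{Arkeryd, L.}: $L^\infty$ estimates for the space-homogeneous Boltzmann equation. \textit{J. Stat. Phys.} \textbf{31}, 347--361 (1983).

\bibitem{Ar} \textsc{Ars\'enio, D.}: On the global existence of mild solutions to the Boltzmann equation for small data in $L^D$. \textit{Comm. Math. Phys.} \textbf{302}, 453--476 (2011).

\bibitem{BGGL} \textsc{Bardos, C., Gamba, I. M., Golse, F. and Levermore, C. D.}: Global solutions of the Boltzmann equation over $\R^D$ near global Maxwellians with small mass. \textit{Comm. Math. Phys.} \textbf{346}, 435--467 (2016).

\bibitem{BCG} \textsc{Bedrossian, J., Chen, J., Gualdani, M. P., Ji, S., Vicol, V. and Yang, J.}: Finite time singularities in the Landau equation with very hard potentials. arXiv:2602.05981 (2026).

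\bibitem{Ca} \textsc{Carleman, T.}: \textit{Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz.} Almqvist \& Wiksell, Uppsala (1957).

\bibitem{CDP} \textsc{Chen, T., Denlinger, R. and Pavlovi\'c, N.}: Small data global well-posedness for a Boltzmann equation via bilinear spacetime estimates. \textit{Arch. Ration. Mech. Anal.} \textbf{240}, 327--381 (2021).

\bibitem{DHM} \textsc{Deng, Y., Hani, Z. and Ma, X.}: Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818 (2024).

\bibitem{DL} \textsc{DiPerna, R. J. and Lions, P.-L.}: On the Cauchy problem for Boltzmann equations: global existence and weak stability. \textit{Ann. of Math.} \textbf{130}, 321--366 (1989).

\bibitem{DHWY} \textsc{Duan, R., Huang, F., Wang, Y. and Yang, T.}: Global well-posedness of the Boltzmann equation with large amplitude initial data. \textit{Arch. Ration. Mech. Anal.} \textbf{225}, 375--424 (2017).

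\bibitem{ESS} \textsc{Escauriaza, L., Seregin, G. and \v{S}ver\'ak, V.}: $L_{3,\infty}$-solutions of the Navier--Stokes equations and backward uniqueness. \textit{Russian Math. Surveys} \textbf{58}, 211--250 (2003).

\bibitem{FRW} \textsc{Fern\'andez-Real, X., Ros-Oton, X. and Weidner, M.}: Regularity for the Boltzmann equation conditional to pressure and moment bounds. \textit{Comm. Math. Phys.} (2025).

\bibitem{GPV} \textsc{Gamba, I. M., Panferov, V. and Villani, C.}: Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation. \textit{Arch. Ration. Mech. Anal.} \textbf{194}, 253--282 (2009).

\bibitem{GHS} \textsc{Golding, W., Henderson, C. and Silvestre, L.}: Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations. arXiv:2605.20426 (2026).

\bibitem{GMM} \textsc{Gualdani, M. P., Mischler, S. and Mouhot, C.}: Factorization of non-symmetric operators and exponential $H$-theorem. \textit{M\'em. Soc. Math. Fr.} \textbf{153} (2017).

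\bibitem{Gu} \textsc{Guo, Y.}: Decay and continuity of the Boltzmann equation in bounded domains. \textit{Arch. Ration. Mech. Anal.} \textbf{197}, 713--809 (2010).

\bibitem{HJ} \textsc{He, L.-B. and Jiang, J.-C.}: Well-posedness and scattering for the Boltzmann equations: soft potential with cut-off. \textit{J. Stat. Phys.} \textbf{168}, 470--481 (2017).

\bibitem{IS} \textsc{Illner, R. and Shinbrot, M.}: The Boltzmann equation: global existence for a rare gas in an infinite vacuum. \textit{Comm. Math. Phys.} \textbf{95}, 217--226 (1984).

\bibitem{ImSi} \textsc{Imbert, C. and Silvestre, L.}: Global regularity estimates for the Boltzmann equation without cut-off. \textit{J. Amer. Math. Soc.} \textbf{35}, 625--703 (2022).

\bibitem{JSW} \textsc{Jiang, N., Shao, F., Wei, D., Zhang, Z. and Zhou, K.}: On blow-up for the cut-off Boltzmann equation with very hard potentials. arXiv:2611.02970 (2026).

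\bibitem{KS} \textsc{Kaniel, S. and Shinbrot, M.}: The Boltzmann equation I. Uniqueness and local existence. \textit{Comm. Math. Phys.} \textbf{58}, 65--84 (1978).

\bibitem{KT} \textsc{Keel, M. and Tao, T.}: Endpoint Strichartz estimates. \textit{Amer. J. Math.} \textbf{120}, 955--980 (1998).

\bibitem{Ko} \textsc{Kozono, H.}: Removable singularities of weak solutions to the Navier--Stokes equations. \textit{Comm. Partial Differential Equations} \textbf{23}, 949--966 (1998).

\bibitem{Li} \textsc{Lions, P.-L.}: Compactness in Boltzmann's equation via Fourier integral operators and applications I, II. \textit{J. Math. Kyoto Univ.} \textbf{34}, 391--427, 429--461 (1994).

\bibitem{OA} \textsc{OpenAI}: Nonuniqueness with local conservation for the hard-sphere Boltzmann equation. Preprint, github.com/openai/math (2026).

\bibitem{To} \textsc{Toscani, G.}: Global solution of the initial value problem for the Boltzmann equation near a local Maxwellian. \textit{Arch. Ration. Mech. Anal.} \textbf{102}, 231--241 (1988).

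\bibitem{Vi} \textsc{Vidav, I.}: Spectra of perturbed semigroups with applications to transport theory. \textit{J. Math. Anal. Appl.} \textbf{30}, 264--279 (1970).

\bibitem{Zhu} \textsc{Zhu, Y.}: Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one. arXiv:2612.02164 (2026).

\end{thebibliography}
\end{document}
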